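\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{defn}{Definition}
\numberwithin{equation}{section}
\newcommand{\OO}{\mathscr{O}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fd}{\mathfrak{d}}

\title{On the square-free sieve for decomposable polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}
A polynomial without repeated factors ought to take square-free values as often as congruence conditions allow. To prove that it does, one must show that few of its values are divisible by the square of a large prime. The sparser the values are, the harder this is.

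We study \emph{decomposable} polynomials, that is, those that split into factors of degree one over $\C$. Polynomials in one variable, binary forms and incomplete norm forms are all of this kind. Each irreducible factor has a degree $d$ and a \emph{rank} $n$, the number of variables on which it really depends. The ratio $d/n$ measures the difficulty of the problem. Over $\Q$, the expected density is known in the following ranges; see section \ref{sec:past} for the sources.

\begin{center}\begin{tabular}{l|l}
one variable & $d\leq 4$\\
two variables & $d\leq 6$\\
forms of rank $n$ & $d\leq 2n+2$
\end{tabular}\end{center}

We obtain the expected density, with a power saving in the error term, over \emph{every number field} and with no assumption of homogeneity, in these ranges:

\begin{center}\begin{tabular}{l|l}
square-free values, linear factors in general position & $d\leq 4n$\\
square-free values, any linear factors & $d\leq 3.85\,n$\\
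$k$-free values, any linear factors & $d\leq (4k-2\log k-6)\,n$
\end{tabular}\end{center}

The precise statements are in section \ref{sec:main}. The first line covers quartics over any number field, binary forms of degree up to $8$, and the norm of $x_1+x_2\theta+\dotsb+x_n\theta^{n-1}$ for any algebraic integer $\theta$ of degree between $n$ and $4n$. For $n=1$ over $\Q$ it is the recent theorem of \cite{OA}, which we do not use. The conjecture in arbitrary degree remains open.

The proof has two parts. In section \ref{sec:sieve} we reduce the problem to counting the prime ideals whose $k$th powers divide values of a linear polynomial $\ell$. Each of them gives an integral point on a variety $\alpha\beta^k=\ell(x)$ of dimension $n+d$. In section \ref{sec:large} we count these points by the determinant method.

In high dimension, that method confines the points to smaller and smaller subvarieties, about which little is known, and one ordinarily pays for the worst case separately in each dimension. Our main new tool, Proposition \ref{prop:count}, shows that the worst cases cannot all happen together. We build a single determinant out of points lying on nested families of subvarieties, so that it profits from congruences in all dimensions at once. No classification of subvarieties is needed.

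\section{Notation}
Let $K\subset\C$ be a number field of degree $d_K$, with ring of integers $\OO_K$. We write $|\mathfrak a|$ for the absolute norm of an ideal, and $\|\xi\|$ for the largest absolute value of a conjugate of an algebraic number $\xi$. An element of $\OO_K$ is \emph{$k$-free} if no $k$th power of a prime ideal divides it; always $k\geq2$. Put
\[B(N)=\{x\in\OO_K^s:\|x_i\|\leq N\text{ for all }i\},\qquad X=N^{d_K},\]
so that $\#B(N)\asymp X^s$.

Throughout, $F\in\OO_K[x_1,\dotsc,x_s]$ is non-constant, decomposable and without repeated factors. We let $\rho(\mathfrak a)$ be the proportion of $x\in(\OO_K/\mathfrak a)^s$ with $F(x)=0$. Up to a constant, an irreducible factor of $F$ over $K$ has the form
\[f=N_{L/K}(\ell)=\ell_1\dotsm\ell_d,\qquad \ell=\omega_0+\omega_1x_1+\dotsb+\omega_sx_s,\]
where $[L:K]=d$ and $\omega_i\in\OO_L$. Its \emph{rank} $n$ is the dimension of the span of the linear parts of the $\ell_j$. This is also the rank of the $\OO_K$-module $\Lambda=\sum_{i\geq1}\OO_K\omega_i$. The span $\mathscr L$ of the $\ell_j$ themselves has dimension $n'\in\{n,n+1\}$, and $1\in\mathscr L$ if $n'=n+1$. We say that $f$ is in \emph{general position} if any $n'$ of the $\ell_j$ are linearly independent.

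Implied constants may depend on $K$, $F$, $k$ and any parameter that has been fixed. The letter $\gamma$ denotes a positive constant of the same kind, not always the same one. We write $\NN=\{0,1,2,\dotsc\}$, and $|u|=\sum u_i$ for $u\in\NN^r$.

For $0<b<1/k$ we set
\begin{equation}\label{eq:theta}
a=1-kb,\qquad g(b)=(b-ab)\frac{\log b}{\log a},\qquad
\Theta_k=\inf_{0<b<1/k}\frac{1-b-g(b)}{ab}.
\end{equation}

\section{Sieving}\label{sec:sieve}
\subsection{Small primes}
For $\eta>0$, let
\[E_\eta(N)=\#\{x\in B(N):\fp^k\mid F(x)\text{ for some }\fp\text{ with }|\fp|>N^\eta\}.\]

\begin{prop}\label{prop:small}
Suppose that $E_\eta(N)\ll X^sN^{-\gamma}$ for each fixed $\eta>0$. Then
\begin{equation}\label{eq:asym}
\frac{\#\{x\in B(N):F(x)\text{ is $k$-free}\}}{\#B(N)}=\prod_{\fp}\bigl(1-\rho(\fp^k)\bigr)+O(N^{-\gamma}).
\end{equation}
\end{prop}
\begin{proof}
The hypersurface $F=0$ has $O(|\fp|^{s-1})$ points modulo $\fp$, of which $O(|\fp|^{s-2})$ are singular. By Hensel's lemma, $\rho(\fp^k)\ll|\fp|^{-2}$. Hence $\rho(\fd^k)\ll|\fd|^{-3/2}$ for $\fd$ square-free. Splitting $B(N)$ into residue classes, we see that the proportion of $x\in B(N)$ with $\fd^k\mid F(x)$ is $\rho(\fd^k)+O(|\fd|^C/N)$ for some constant $C$.

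Let $Z=N^\eta$, with $\eta$ small in terms of $C$, and let
\[\chi(x)=\sum_{|\fd|\leq Z,\ \fd^k\mid F(x)}\mu(\fd).\]
The average of $\chi$ over $B(N)$ is the product in (\ref{eq:asym}) plus $O(Z^{-1/2})$. If $\chi(x)$ is not the indicator of $F(x)$ being $k$-free, then either $x$ is counted by $E_\eta(N)$, or $\fd^k\mid F(x)$ for a square-free $\fd$ with $Z<|\fd|\leq Z^2$. The latter happens for $O(X^sZ^{-1/2})$ points. Finally, $\chi(x)\ll_\epsilon N^\epsilon$ for every $\epsilon>0$ when $F(x)\ne0$, and $\chi(x)\ll Z$ at the $O(X^s/N)$ zeros of $F$.
\end{proof}

\subsection{From points to prime ideals}
Given a factor $f=N_{L/K}(\ell)$, let $\mathscr P_f(N)$ be the set of primes $\fP$ of $L$ such that $\fP^k\mid\ell(x)$ for some $x\in B(N)$ with $\ell(x)\neq0$.

\begin{prop}\label{prop:reduce}
Suppose that $\#\mathscr P_f(N)\ll X^{n-\gamma}$ for every irreducible factor $f$ of $F$, where $n$ is the rank of $f$. Then $E_\eta(N)\ll X^sN^{-\gamma}$ for each fixed $\eta>0$.
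\end{prop}
\begin{proof}
We use Ekedahl's sieve in the form given in \cite{Bh}, Thm.~3.3: if two polynomials in $\Z[y_1,\dotsc,y_m]$ are coprime over $\Q$, then their values have a common prime factor $p>Z$ at only $O(N^m/Z+N^{m-1})$ integer points of $[-N,N]^m$. Let $G\in\OO_K[x]$ be a linear combination of the partial derivatives of $F$ that is coprime to $F$. Then $N_{K/\Q}F$ and $N_{K/\Q}G$ are coprime polynomials in the $sd_K$ integer coordinates of $x$. Hence only $O(X^sN^{-\gamma})$ points of $B(N)$ are singular points of $F=0$ modulo some $\fp$ with $|\fp|>N^\eta$.

Let $x$ be any other point counted by $E_\eta(N)$, with $F(x)\ne0$ and $N$ large. Modulo a prime of the splitting field above $\fp$, exactly one linear factor of $F$ vanishes at $x$. Thus, for some factor $f=N_{L/K}(\ell)$, we have $\fP^k\mid\ell(x)$ for a prime $\fP$ that is unramified and of degree one over $\fp$. The value $\xi=\ell(x)$ lies in $\omega_0+\Lambda$, satisfies $\|\xi\|\ll N$, and comes from $O(X^{s-n})$ points $x$. It is therefore enough to show that there are $O(X^nN^{-\gamma})$ pairs $(\xi,\fP)$.

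The lattice $\Lambda\cap\fP^k$ has $\Z$-rank $nd_K$ and index $|\fP|^k$ in $\Lambda$. Let $\mu_1\leq\dotsb\leq\mu_{nd_K}$ be its successive minima for $\|\cdot\|$. As the lattice is an $\OO_K$-module, the last $d_K$ minima have the same order of magnitude. The number of $\xi$ for a given $\fP$ is $\ll\prod_i(1+N/\mu_i)$. Fix a small $\epsilon>0$.

The primes with $\mu_{nd_K}\leq N$ contribute $\ll\sum X^n|\fP|^{-k}\ll X^nN^{-\eta}$. Those with $\mu_1>N^{1-\epsilon}$ contribute $\ll X^{n\epsilon}\#\mathscr P_f(N)$. Each remaining prime contributes $\ll(N/\mu_1)^{(n-1)d_K}$. For $R\leq N$ there are $O(R^{nd_K})$ primes with $R\leq\mu_1<2R$, because a non-zero element of $\Lambda$ of size at most $2N$ has $O(1)$ prime factors of norm above $N^\eta$. Summing over dyadic $R\leq N^{1-\epsilon}$, we find that the remaining primes contribute $O(X^{n-\epsilon})$.
\end{proof}

\section{Large prime power divisors}\label{sec:large}
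\subsection{A bound for integral points}
Give the coordinates $y_1,\dotsc,y_M$ of $\mathbb A^M$ positive weights $w_1,\dotsc,w_M$. For an irreducible complex variety $Y\subset\mathbb A^M$ of dimension $r$, let $h_Y(t)$ be the dimension of the space of functions on $Y$ spanned by the monomials of weight at most $t$. Put
\[\Delta(Y)=\liminf_{t\to\infty}r!\,h_Y(t)/t^r.\]
Fix a locally closed variety $\mathscr V\subset\mathbb A^M$ over $K$ of dimension $D$, a number $b>0$, and numbers $\Delta_1,\dotsc,\Delta_D>0$ such that $\Delta(Y)\geq\Delta_r$ for every irreducible complex subvariety $Y\subset\mathscr V$ of dimension $r\geq1$.

\begin{defn}
A \emph{descent} of a sequence $b\geq\delta_1\geq\dotsb\geq\delta_D\geq\delta_{D+1}=0$ is an index $r$ with $\delta_r>\delta_{r+1}$. The sequence is \emph{admissible} if $\delta_1\dotsm\delta_r\leq1/\Delta_r$ at every descent $r$.
\end{defn}

\begin{prop}\label{prop:count}
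Let $N$ tend to infinity through a sequence. For each $N$, let $S_N\subset\mathscr V(K)\cap\OO_K^M$ be a non-empty set of points with $\|y_i\|\leq N^{w_i+o(1)}$. Suppose that any ideal modulo which two distinct points of $S_N$ are congruent has norm at most $X^{b+o(1)}$. Then
\[\limsup\frac{\log\#S_N}{\log X}\leq\sup\{\delta_1+\dotsb+\delta_D:\delta\text{ admissible}\}.\]
\end{prop}

The proof takes up the next three subsections. We may assume that the $\limsup$ is a limit.

\subsection{Ultraproducts and towers}
Fix a non-principal ultrafilter on the sequence of values of $N$. Let $\mathbb K$ and $\OO$ be the ultrapowers of $K$ and $\OO_K$, and let $S\subset\OO^M$ be the ultraproduct of the $S_N$. As $\mathbb K$ has the cardinality of the continuum, we may identify its algebraic closure with $\C$, compatibly with $K\subset\C$.

A set, map or ideal is \emph{internal} if it is an ultraproduct of sets, maps or ideals. We shall use countable saturation: an internal set covered by countably many internal sets is covered by finitely many of them. For an ultraproduct $A$ of finite sets and a non-zero internal ideal $\mathfrak a$, put
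\[e(A)=\lim\frac{\log\#A_N}{\log X},\qquad \deg\mathfrak a=\lim\frac{\log|\mathfrak a_N|}{\log X},\]
the limits being taken along the ultrafilter. If $\mathfrak a$ divides a non-zero $y\in\OO$ with $\|y\|\leq N^{w+o(1)}$, then $\deg\mathfrak a\leq w$.

Fix $\epsilon>0$. Let $\mathscr Q$ be the internal set of prime ideals with norm between $X^\epsilon$ and $2X^\epsilon$. Its elements have degree $\epsilon$, and $e(\mathscr Q)=\epsilon$.

Let $Y$ be an irreducible variety of dimension $r$, and let $\fq\in\mathscr Q$. A residue class in $(\OO/\fq)^M$ is \emph{smooth} for $Y$ if there are $G_1,\dotsc,G_{M-r}\in\OO[y]$ vanishing on $Y$ such that some maximal minor of their Jacobian matrix is non-zero on the class.

\begin{defn}
A \emph{tower} has a dimension $r$, an irreducible closed variety $Y$ of dimension $r$, a set of points in $S\cap Y$, and a \emph{profile} in $\mathbb R^r$. A tower of dimension $0$ is a point of $S$. A tower of dimension $r\geq1$ is given by $Y$, a finite set $Q\subset\mathscr Q$, and a family of towers, its \emph{branches}, all of one dimension $r'<r$ and one profile $\delta'$. Its points are those of its branches. We require that
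\begin{enumerate}
\item the varieties of the branches lie in $Y$, have bounded degree, and have Zariski dense union in $Y$;
\item for each $\fq\in Q$, all points of the tower lie in one class modulo $\fq$, and this class is smooth for $Y$;
\item no prime of $Q$ occurs at any level of any branch.
\end{enumerate}
The profile is $\delta_i=\delta_i'+\epsilon\,\#Q$ for $1\leq i\leq r$, where $\delta_i'=0$ for $i>r'$.
\end{defn}

Write $u\in\NN^r$ as $(u',u'')$, with $u'\in\NN^{r'}$ and $u''\in\NN^{r-r'}$. A \emph{configuration} in a tower is a family of its points $(P_u)_{u\in E}$, with $E\subset\NN^r$ finite, obtained as follows. In dimension $0$, it has at most one member. In dimension $r\geq1$, we choose finitely many values of $u''$ and, for each of them, a branch and a configuration $(P_{(u',u'')})_{u'}$ in that branch. The \emph{order} of the configuration is $\sum_{u\in E}|u|$.

\subsection{Determinants on towers}
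A \emph{jet of order at most $h$} at a smooth point $P\in Y$ is a linear functional on $\C[Y]$ that vanishes on $\mathfrak m_P^{h+1}$. The next lemma says that jets can be traded for points of a tower at no cost in order.

\begin{lem}\label{lem:trade}
Consider a tower with variety $Y$, and a subspace $V\subset\C[Y]$ of dimension $m$. Suppose that $m$ jets at one smooth point of $Y$, of total order at most $W$, are linearly independent on $V$. Then there is a configuration of $m$ points, of order at most $W$, whose evaluation functionals are linearly independent on $V$.
\end{lem}

We shall apply the lemma to one block of functionals at a time. Suppose that a basis of the dual of a space of functions contains a block of jets at one smooth point of the variety of a tower. The common kernel of the functionals outside the block has dimension equal to the size of the block, and the block is independent on it. By the lemma, we can replace the block by a configuration of no greater order and still have a basis. We call this \emph{trading} the block.

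\begin{proof}
We use induction on the dimension $r$, the case $r=0$ being trivial.

We first put the branches in an algebraic family. Their varieties give points on finitely many Chow varieties. Take a minimal closed subset $\Pi$ of these such that the branches belonging to $\Pi$ have dense union in $Y$. Then $\Pi$ is irreducible, the branches give a dense subset $\Pi_0$ of $\Pi$, and their union stays dense when a proper closed subset is removed from $\Pi$. After such a removal, $\Pi$ is smooth, and there is an irreducible $\mathscr Z\subset\Pi\times Y$, dominating $Y$, whose fibres over $\Pi_0$ are varieties of branches.

By generic smoothness, we can find $r'$ of the coordinates, say $y'$, and a dense open set $\mathscr Z^\circ\subset\mathscr Z$ on which the map to $\Pi\times\mathbb A^{r'}$ is \'etale and the map to $Y$ is a submersion into the smooth locus. The derivatives with respect to $y'$ are then algebraic vector fields on $\mathscr Z^\circ$, tangent to the fibres over $\Pi$. Restrict to a suitable small polydisc in $\Pi$ of dimension $r-r'$, with coordinates $z$. Then $(y',z)$ are analytic coordinates on a connected open subset of $Y$, and the sets $z=\text{const}$ lie in fibres of $\mathscr Z$.

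Let $\vec f$ be a basis of $V$, written as a row. Order $\NN^r$ by $|u|$, and then lexicographically. Let $E$ be the set of $u$ for which the derivative $\partial^u\vec f$ in the coordinates $(y',z)$ is not a combination of earlier derivatives with meromorphic coefficients. Differentiating such a relation shows that $E$ is closed under decreasing a coordinate.

The number of $u\in E$ with $|u|\leq h$ is the generic rank $m_h$ of the map $V\to\C[Y]/\mathfrak m_P^{h+1}$. The rank at any smooth point is at most $m_h$, and so at most $m_h$ of the given jets have order at most $h$. Hence $\#E=m$ and
\[\sum_{u\in E}|u|=\sum_{h\geq0}(m-m_h)\leq W.\]

Move the origin to a point where $\det(\partial^u\vec f)_{u\in E}$ has a value $c\ne0$. Since $E$ is closed under decreasing a coordinate, we can form finite differences in $z$ by row operations. This gives
\[\det\bigl(\partial_{y'}^{u'}\vec f\,(0,\tau u'')\bigr)_{u\in E}=\tau^{\sum_{u\in E}|u''|}\,(c+O(\tau))\qquad(\tau\to0).\]
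Let $E''$ be the set of values taken by $u''$. We have shown that the regular function
\[(\zeta_{u''})\mapsto\det\bigl(\partial_{y'}^{u'}\vec f\,(\zeta_{u''})\bigr)_{u\in E}\]
on the irreducible variety $(\mathscr Z^\circ)^{E''}$ is not identically zero. The map $\mathscr Z^\circ\to\Pi$ is open, so the function is non-zero at some tuple of points lying over $\Pi_0$.

We now have a basis of the dual of $V$ that consists, for each $u''\in E''$, of a block of jets of orders at most $|u'|$ at a smooth point of the variety of a branch. By the inductive hypothesis we may trade these blocks one after another. The resulting configuration has order at most $\sum_{u\in E}(|u'|+|u''|)\leq W$.
\end{proof}

\begin{lem}\label{lem:product}
A tower with variety $Y$ and profile $\delta_1\geq\dotsb\geq\delta_r>0$ satisfies $\delta_1\dotsm\delta_r\leq1/\Delta(Y)$.
\end{lem}
\begin{proof}
Let $f_1,\dotsc,f_m$ be monomials that are linearly independent on $Y$. By Lemma \ref{lem:trade}, there are configurations $(P_u)_{u\in E}$ of $m$ points with
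\[\mathscr D=\det(f_i(P_u))\ne0.\]
Choose one of \emph{least order}. We claim that $\mathscr D$ is divisible by an ideal of degree $\sum_{u\in E}\delta\cdot u$.

The configuration is made up of finitely many nested blocks: the whole, its parts in the chosen branches, their parts, and so on. Each block is a configuration in a tower, and has its own order and its own set $Q$. Fix a prime $\fq$. By (3), the blocks whose set $Q$ contains $\fq$ are disjoint. Let $W_\fq$ be the sum of their orders.

Consider one of these blocks. Let $Y_0$ be the variety of its tower, and $P_0$ one of its points. By (2), the formal implicit function theorem applies at $P_0$ over the local ring $\OO_\fq$. Thus, for any $A\in\NN$ and every point $P$ of the block,
\[f_i(P)\equiv\sum_{|v|<A}T_v(f_i)\,(P-P_0)^v\pmod{\fq^A}.\]
Here the monomials $(P-P_0)^v$ involve only the $\dim Y_0$ coordinates outside the non-zero minor, and the $T_v(f_i)\in\OO_\fq$ are the Taylor coefficients of $f_i$ on $Y_0$ in those coordinates. The functional $T_v$ is a jet of order at most $|v|$, and $\fq^{|v|}$ divides $(P-P_0)^v$.

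Take $A>W_\fq$. Substitute these expansions in all the blocks belonging to $\fq$, and expand $\mathscr D$ by multilinearity. Each term is a multiple of $\fq^{\sum|v|}$ times a determinant in which those blocks have been replaced by jets. If such a determinant were non-zero with $\sum|v|<W_\fq$, we could trade the blocks of jets and obtain a configuration of smaller order with non-zero determinant. Hence $\fq^{W_\fq}\mid\mathscr D$. The definition of the profile gives $\epsilon\sum_\fq W_\fq=\sum_{u\in E}\delta\cdot u$, and the claim follows.

If $f_i$ has weight $t_i$, then $\|\mathscr D\|\leq N^{t_1+\dotsb+t_m+o(1)}$. Therefore
\[\sum_{u\in E}\delta\cdot u\leq t_1+\dotsb+t_m.\]
As $i\to\infty$, the $i$th smallest value of $\delta\cdot u$ on $\NN^r$ is asymptotic to $(r!\,i\,\delta_1\dotsm\delta_r)^{1/r}$. If we choose the monomials greedily by weight, then $t_i\leq(1+o(1))(r!\,i/\Delta(Y))^{1/r}$. Now let $m\to\infty$.
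\end{proof}

\subsection{Building towers}
\begin{proof}[Proof of Proposition \ref{prop:count}]
Let $l=\lfloor b/\epsilon\rfloor+1$. By Ramsey's theorem, there is an integer $R$ such that, for any colouring of the subsets of $\{1,\dotsc,R\}$ with $M+1$ colours, there is a set of $l$ indices whose subsets have colours depending only on their cardinality.

We work with tuples $\omega=(P,\fq_1,\dotsc,\fq_R)\in S\times\mathscr Q^R$. Call an internal set $\Omega$ of tuples \emph{large} if $e(\Omega)=e(S)+R\epsilon$. A finite union of internal sets that are not large is not large. For $T\subset\{1,\dotsc,R\}$, let
\[\pi_T(\omega)=(\fq_i,\ P\bmod\fq_i)_{i\in T},\]
and call the fibres of $\pi_T$ the \emph{$T$-cells}.

\emph{Step 1: charts.}
A \emph{$T$-chart of dimension $r$} on $\Omega$ is an internal function of $\pi_T(\omega)$ whose values are tuples $G_1,\dotsc,G_{M-r}\in\OO[y]$, subject to two conditions. First, for some constant $C$, all degrees are at most $C$ and all coefficients have size at most $N^C$. Second, for every $\omega\in\Omega$, the $G_i$ vanish at $P$, and a fixed maximal minor $J$ of their Jacobian matrix does not. The empty tuple is a chart of dimension $M$.

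Choose a large $\Omega$, and a $T$-chart $(G_T,J_T)$ on $\Omega$ of dimension $r_T$ for every $T$, so that $\sum_Tr_T$ is as small as possible. Let $Y_T(\omega)$ be the unique component of $\{G_T=0\}$ through $P$. It has dimension $r_T$ and bounded degree.

If $i\notin T$, then $J_T(P)$ does not depend on $\fq_i$, and it has $O(1)$ prime factors in $\mathscr Q$. After removing from $\Omega$ a set that is not large, we may thus assume that $\fq_1,\dotsc,\fq_R$ are always distinct, and that
\begin{equation}\label{eq:good}
\fq_i\nmid J_T(P)\qquad\text{whenever }i\notin T.
\end{equation}

\emph{Step 2: density.}
Fix $T$. For each coordinate $y_i$ outside the minor $J_T$, let $\partial_iH$ be the Jacobian determinant of $(G_T,H)$ with respect to the coordinates of the minor together with $y_i$. The $\partial_i$ are derivations, and they span the tangent spaces of $Y_T(\omega)$ near $P$.

For an internal $\Omega'\subset\Omega$ and $t\in\NN$, let $A(\Omega',T,t)$ be the set of $\omega\in\Omega'$ with the following property: some $H\in\OO[y]$ of degree at most $t$ vanishes at all points of the $T$-cell of $\omega$ in $\Omega'$, while $\partial_{i_1}\dotsm\partial_{i_j}H(P)\ne0$ for some $i_1,\dotsc,i_j$ with $j\leq t$. This set is internal. We claim that it is not large.

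By Cramer's rule, the polynomials of degree at most $t$ that vanish on a cell have a basis with integral coefficients of size $N^{O(1)}$. We can choose this basis as an internal function of the cell, take $H$ from it, and take $j\geq1$ minimal. If $A(\Omega',T,t)$ were large, then the position of $H$ in the basis and the indices $i_1,\dotsc,i_j$ would be constant on a large subset. On that subset, adjoining $\partial_{i_2}\dotsm\partial_{i_j}H$ to $G_T$ would give a $T$-chart of dimension $r_T-1$. This contradicts minimality.

Let $\mathscr A$ be the smallest family of sets that contains $\emptyset$, is closed under finite unions, and contains every $A(\Omega-A',T,t)$ with $A'\in\mathscr A$. It is countable, and its members are internal and not large. By saturation, $\Omega^*=\Omega-\bigcup\mathscr A$ is not empty.

Let $\omega\in\Omega^*$, and let $H\in\OO[y]$ vanish on the $T$-cell of $\omega$ in $\Omega^*$. By saturation, $H$ vanishes on the $T$-cell of $\omega$ in $\Omega-A'$ for some $A'\in\mathscr A$. As $\omega$ lies in none of the sets $A(\Omega-A',T,t)$, all derivatives $\partial_{i_1}\dotsm\partial_{i_j}H$ vanish at $P$. Thus $H$ vanishes on $Y_T(\omega)$. We conclude that
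\begin{equation}\label{eq:dense}
\begin{gathered}
Y_T(\omega)\text{ is a component of the Zariski closure}\\
\text{of the set of points of the $T$-cell of $\omega$ in }\Omega^*.
\end{gathered}
\end{equation}
In particular, $Y_T(\omega)$ is the closure of a subvariety of $\mathscr V$. If $T\subset T'$, then $G_T$ vanishes on $Y_{T'}(\omega)$, and so $Y_{T'}(\omega)\subset Y_T(\omega)$.

\emph{Step 3: counting.}
After renumbering, $r_T$ depends only on $j=\#T$ for $T\subset\{1,\dotsc,l\}$; call it $r_j$. Put $T_j=\{1,\dotsc,j\}$. Since $l\epsilon>b$, the value of $\pi_{T_l}$ determines $P$. Hence $D\geq r_0\geq\dotsb\geq r_l=0$.

Given $\pi_{T_j}(\omega)$ and $\fq_{j+1}$, the point $P\bmod\fq_{j+1}$ solves $G_{T_j}=0$, $J_{T_j}\ne0$, by (\ref{eq:good}). B\'ezout's theorem leaves $O(X^{\epsilon r_j})$ possibilities for it. As $\Omega$ is large, we get $e(S)\leq\epsilon\sum_jr_j$. Define
\[\delta_i=\epsilon\cdot\max\{j\geq1:r_{j-1}=r_j\geq i\},\]
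with $\delta_i=0$ if there is no such $j$. Then $b\geq\delta_1\geq\dotsb\geq\delta_D\geq0$. The sequence $r_j$ drops at most $D$ times, so at most $\delta_i/\epsilon+D+1$ of its terms are $\geq i$. Therefore
\[e(S)\leq\delta_1+\dotsb+\delta_D+D(D+1)\epsilon.\]
As $\epsilon$ is arbitrary, it remains to show that $\delta$ is admissible.

\emph{Step 4: admissibility.}
Let $r$ be a descent and $j=\delta_r/\epsilon$. Then $r_{j-1}=r_j=r$. By a \emph{node} at $r$ we mean a non-empty set consisting of all $\omega\in\Omega^*$ with given $\pi_{T_j}(\omega)$ and given $Y=Y_{T_j}(\omega)$. By (\ref{eq:dense}), the points of a node are dense in $Y$. For $i\leq j$, the variety $Y_{T_j-\{i\}}(\omega)$ contains $Y$ and has the same dimension, so it equals $Y$. By (\ref{eq:good}), the class of $P$ modulo $\fq_i$ is therefore smooth for $Y$.

A node at $r$ is a union of nodes at the next smaller descent, if there is one. We take these as its branches; at the smallest descent, the branches are single points. Attach the primes $\fq_1,\dotsc,\fq_j$ to a chosen node at $r$. To each node below it, attach those primes that are fixed on that node but not on its parent. The result is a tower of profile $(\delta_1,\dotsc,\delta_r)$. Lemma \ref{lem:product} gives $\delta_1\dotsm\delta_r\leq1/\Delta_r$.
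\end{proof}

\subsection{The variety of factorizations}
Let $\ell_1,\dotsc,\ell_d$ be pairwise non-proportional polynomials of degree one in $x_1,\dotsc,x_n$, whose linear parts have rank $n$. Let $\mathscr V$ be the variety
\begin{equation}\label{eq:V}
\alpha_j\beta_j^k=\ell_j(x)\ne0\qquad(1\leq j\leq d),
\end{equation}
of dimension $D=n+d$. Give the $x_i$, $\alpha_j$ and $\beta_j$ the weights $1$, $a$ and $b$, where for now $a,b\in(0,1)$ are arbitrary. Put
\[\lambda=\frac1b+\frac ka,\qquad\kappa=\frac1{\max(a,b)},\]
so that $\lambda\geq\kappa\geq1$. If $a=1-kb$, then $\lambda=1/(ab)$.

Let $Y\subset\mathscr V$ be irreducible of dimension $r\geq1$. Let $w\leq n$ be the transcendence degree of the subfield $\C(x)$ of $\C(Y)$. Since $\C(Y)=\C(x,\beta)$, there is a set $I$ of $r-w$ indices such that the $\beta_j$, $j\in I$, are algebraically independent over $\C(x)$.

\begin{lem}\label{lem:deg}
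We have $\Delta(Y)\geq\lambda^{r-w}\geq\lambda^{r-n}$.
\end{lem}
\begin{proof}
For $e\in\Z$, let $c=\max(0,\lceil-e/k\rceil)$ and
\[m_j(e)=\alpha_j^c\beta_j^{e+kc}=\ell_j^c\,\beta_j^e.\]
This monomial has weight $be$ if $e\geq0$, and weight $a|e|/k+O(1)$ if $e<0$. Multiply the products $\prod_{j\in I}m_j(e_j)$ by the monomials in $w$ algebraically independent coordinates of $x$. The functions so obtained are linearly independent on $Y$, and $(\lambda^{r-w}+o(1))\,t^r/r!$ of them have weight at most $t$.
\end{proof}

\begin{lem}\label{lem:deggen}
If the $\ell_j$ are in general position and $r<d$, then $\Delta(Y)\geq\lambda^{r-n}\kappa^{n/2}$.
\end{lem}
\begin{proof}
At least $w+1$ indices lie outside $I$. By general position, the corresponding $\ell_j$ and at most $n-w$ others span $\mathscr L$, and hence generate $\C(x)$. We can therefore choose a transcendence basis $(\ell_j)_{j\in J}$ of $\C(x)$ with $\#(J-I)\geq2w-n$.

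Assign positive real values, linearly independent over $\Q$, to the $\ell_j$ with $j\in J$ and the $\beta_j$ with $j\in I$. Extend the resulting monomial valuation to a real valuation $\nu$ of $\C(Y)$. Let $v=\min_j\nu(\ell_j)$ and
\[\Sigma=J\cup\{j:\nu(\ell_j)>v\}.\]
The $\ell_j$ with $\nu(\ell_j)>v$ lie in a proper subspace of $\mathscr L$, so there are at most $n'-1$ of them. At most one $j\in J$ has $\nu(\ell_j)=v$. If $n'=n+1$, there is no such $j$, since then $1\in\mathscr L$ and $v\leq0$. In either case $\#\Sigma\leq n$. Thus $I_0=I-\Sigma$ has
\[i_0\geq(r-w)-(n-(2w-n))=r-2n+w\]
elements, and $\nu(\ell_j)=v$ for all $j\in I_0$.

Suppose that $v\ne0$, and let $\ell_*$ be one of the $\ell_j$ with value $v$. As $v$ lies in the $\Q$-span of the $\nu(\ell_j)$, $j\in J$, the numbers $v$ and $\nu(\beta_j)$, $j\in I_0$, are independent over $\Q$. The values of all the $\alpha_j$ and $\beta_j$ span a $\Q$-space of dimension $r$. So we can complete these numbers to a basis with the values of $r-i_0-1$ functions $z_i$ chosen among the $\alpha_j$ and $\beta_j$. The functions
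\[\ell_*^{u_0}\prod_iz_i^{u_i}\prod_{j\in I_0}m_j(e_j)\qquad(u_i\in\NN,\ e_j\in\Z)\]
have distinct values, and so are linearly independent. Counting them gives
\[\Delta(Y)\geq\lambda^{i_0}\kappa^{r-i_0-1}\geq\lambda^{r-2n+w}\kappa^{2n-w-1}.\]
If $v=0$, we use one more $z_i$ in place of $\ell_*$, and gain a further factor $\kappa$.

This proves the lemma when $w=n\geq2$. When $w=n=1$, one of the $\ell_j$ has positive value, which forces the others to have value $0$; so $v=0$, and $\Delta(Y)\geq\lambda^{r-1}\kappa$. When $w<n$, the geometric mean of the last display and the bound $\lambda^{r-w}$ is $\lambda^{r-n}\kappa^{(2n-w-1)/2}\geq\lambda^{r-n}\kappa^{n/2}$.
\end{proof}

\subsection{Counting prime ideals}
\begin{prop}\label{prop:primes}
Let $f$ be an irreducible factor of $F$, of degree $d$ and rank $n$. Suppose that $d<\Theta_kn$, or else that $k=2$, $f$ is in general position and $d\leq4n$. Then $\#\mathscr P_f(N)\ll X^{n-\gamma}$.
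\end{prop}
\begin{proof}
Suppose not. Every $\fP\in\mathscr P_f(N)$ has $|\fP|\ll X^{d/k}$. After a dyadic subdivision, we find $b\in[0,1/k]$ and a sequence of values of $N$ along which $\mathscr P_f(N)$ contains at least $X^{n-o(1)}$ primes of norm $X^{db+o(1)}$. Counting ideals, we see that $b\geq n/d$.

Fix integral ideals $\mathfrak c$ representing the ideal classes of $L$, and a positive integer $c$ divisible by every $\mathfrak c^k$. For each of our primes, choose a non-zero value $\xi$ of $\ell$ on $B(N)$ that is divisible by $\fP^k$, and write $\fP\mathfrak c=(\beta)$. By Dirichlet's unit theorem, we may take all conjugates of $\beta$ to have absolute value $N^{b+o(1)}$. Then
\[c\xi=\alpha\beta^k,\qquad\alpha\in\OO_L,\qquad\|\alpha\|\leq N^{1-kb+o(1)}.\]
At the cost of a constant factor, we may assume that the $\beta$ are distinct.

Choose $K$-bases of $K\Lambda$ and $L$ whose $\OO_K$-spans contain $\Lambda$ and $\OO_L$. The coordinates of $(\xi-\omega_0,\alpha,\beta)$ form a set $S_N\subset\OO_K^{n+2d}$ with $\#S_N\geq X^{n-o(1)}$. It lies on a variety over $K$ that takes the form (\ref{eq:V}) when we use the conjugates of $\alpha$ and $\beta$ over $K$ as coordinates. This change of coordinates respects weights. Since the $\beta$ are distinct, two points of $S_N$ can be congruent only modulo ideals of norm at most $X^{b+o(1)}$.

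We apply Proposition \ref{prop:count} with $a=1-kb$, or with any small $a>0$ if $b=1/k$. The numbers $\Delta_r$ are supplied by Lemma \ref{lem:deg} and, in general position, by Lemma \ref{lem:deggen}. It follows that the supremum of $\sum\delta_i$ over admissible sequences is at least $n$.

If $b=1/k$, this contradicts (\ref{eq:A1}), whose right side tends to $nb<n$ as $a\to0$. If $b<1/k$ and $d<\Theta_kn$, it contradicts (\ref{eq:A2}). In the remaining case we have $k=2$ and $1/4\leq b<1/2$, and it contradicts Lemma \ref{lem:four}.
\end{proof}

\section{Power-free values}\label{sec:main}
Recall that $K$ is any number field, and that $F\in\OO_K[x_1,\dotsc,x_s]$ has no repeated factors and splits over $\C$ into factors of degree one.

\begin{thm}\label{thm:sq}
Suppose that every irreducible factor of $F$, of degree $d$ and rank $n$, either satisfies $d\leq3.85\,n$, or is in general position and satisfies $d\leq4n$. Then there is a $\gamma>0$ such that the number of $x\in B(N)$ with $F(x)$ square-free is
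\[\#B(N)\cdot\Bigl(\prod_\fp\bigl(1-\rho(\fp^2)\bigr)+O(N^{-\gamma})\Bigr).\]
The product is positive unless some $\fp^2$ divides every value of $F$.
\end{thm}
\begin{proof}
Combine Propositions \ref{prop:small}, \ref{prop:reduce} and \ref{prop:primes} with Lemma \ref{lem:theta}. The last statement holds because $\rho(\fp^2)\ll|\fp|^{-2}$.
\end{proof}

\begin{thm}\label{thm:k}
Let $k\geq2$. The asymptotic formula (\ref{eq:asym}) holds if every irreducible factor of $F$ satisfies $d<\Theta_kn$, and in particular if every factor satisfies $d\leq(4k-2\log k-6)\,n$.
\end{thm}
\begin{proof}
The same four results apply.
\end{proof}

\begin{cor}
Over any number field $K$, the conclusion of Theorem \ref{thm:sq} holds for
\begin{enumerate}
\item polynomials in one variable, without repeated factors, whose irreducible factors have degree at most $4$;
\item binary forms, without repeated factors, whose irreducible factors have degree at most $8$;
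\item the norms from $K(\theta)$ to $K$ of
\[x_1+x_2\theta+\dotsb+x_n\theta^{n-1}\quad\text{and}\quad x_1+x_2\theta+\dotsb+x_n\theta^{n-1}+\theta^n,\]
where $\theta$ is an algebraic integer of degree $d$ over $K$ and $2\leq n<d\leq4n$.
\end{enumerate}
\end{cor}
\begin{proof}
In each case, general position follows from the non-vanishing of Vandermonde determinants.
\end{proof}

\section{Earlier work and open questions}\label{sec:past}
In one variable over $\Q$, cubics were treated by Hooley \cite{Ho1} and quartics in \cite{OA}. The latter paper also gives $(d-2)$-free values, completing a result of Browning \cite{Br}. Binary forms of degree at most $6$ are due to Greaves \cite{Gr}. His theorem was extended by Hooley \cite{Ho2} to inhomogeneous decomposable polynomials in two variables, and by Xiao \cite{Xi} to forms with $d\leq2n+2$. Helfgott \cite{He} sharpened the error terms of Hooley and Greaves, and raised the question of the extension to number fields. For binary forms with factors of degree at most $8$, Propositions \ref{prop:reduce} and \ref{prop:primes} bound the term $\delta(P(x,y))$ of \cite{He} by $O(N^{2-\gamma})$. In arbitrary degree, the known results depend on the $abc$ conjecture \cite{Gra,Po}.

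Several ingredients are borrowed. The truncation in Proposition \ref{prop:small} is as in \cite{He}, and the use of lattices in Proposition \ref{prop:reduce} goes back to \cite{Gr}. The factorization $\xi=\alpha\beta^k$ was used by Nair \cite{Na}, and was combined with determinants in \cite{HB2}, \cite{Re} and \cite{OA}. The determinant method is due to Bombieri and Pila \cite{BP} and, in its $p$-adic form, to Heath-Brown \cite{HB1}. The simultaneous use of many auxiliary primes is due to Salberger \cite{Sa}. The device of deleting one prime in order to prove good reduction at that prime is taken from \cite{OA}, \S3. The quantity $e(A)$ is Hrushovski's coarse dimension \cite{Hr}, and the determinant $\det(\partial^u\vec f)$ in Lemma \ref{lem:trade} is a classical generalized Wronskian.

The closest relative of Proposition \ref{prop:count} is the affine counting theorem in \cite{OA}, \S3. In our notation, that theorem gives the exponent
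\[\sum_{i=1}^D\max_{r\geq i}\Delta_r^{-1/r}.\]
Our exponent is never larger. It is often smaller, because it constrains the products $\delta_1\dotsm\delta_r$ and not just the individual $\delta_r$. The improvement comes from Lemmas \ref{lem:trade} and \ref{lem:product}.

Better bounds for the degrees of subvarieties would raise the constant $4$, but not by much. For $k=2$ and $b=1/4$ we have $\Delta(\mathscr V)=8^d$. When $d\geq4.5\,n$, the constant sequence $\delta_i=8^{-d/(n+d)}$ is admissible and has sum greater than $n$. To go further, one needs more than congruences on $\mathscr V$.

\appendix
\section{Admissible sequences}
Here $D=n+d$, and the $\Delta_r$ are those given by Lemmas \ref{lem:deg} and \ref{lem:deggen}.

\begin{lem}\label{lem:basic}
Every admissible sequence satisfies
\begin{equation}\label{eq:A1}
\sum_i\delta_i\leq\frac D\lambda+n\Bigl(b-\frac1\lambda\Bigr)\frac{\log\lambda}{\log(\lambda b)}.
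\end{equation}
If $a=1-kb$, this reads
\begin{equation}\label{eq:A2}
\sum_i\delta_i\leq n\,(b+g(b))+d\,ab.
\end{equation}
\end{lem}
\begin{proof}
Let $U=\log\lambda/\log(\lambda b)$, and define $t_i\in[0,1]$ by
\[\max(\delta_i,1/\lambda)=(\lambda b)^{t_i}/\lambda.\]
The last index with $t_i>0$, if there is one, is a descent. Since $\Delta_r\geq\lambda^{r-n}$, this gives $\sum t_i\leq nU$. By convexity, $\delta_i\leq1/\lambda+(b-1/\lambda)t_i$. Now sum over $i$.
\end{proof}

\begin{lem}\label{lem:theta}
We have $\Theta_2>3.85$, and $\Theta_k>4k-2\log k-6$ for all $k\geq2$.
\end{lem}
\begin{proof}
We can write $g(b)=b\log(1/b)\,\psi(a)$, where
\[\psi(a)=\frac{1-a}{\log(1/a)}=\int_0^1a^t\,dt.\]
The function $\psi$ is concave. On $(0,1)$ it satisfies $\psi(a)\leq(1+a)/2$ and $\psi'(a)\geq1/2$. Putting $u=kb$, we obtain, for any $c\geq0$,
\[\begin{aligned}
k\,(b+g(b)+c\,ab)&\leq u+u\Bigl(1-\frac u2\Bigr)\log\frac ku+c\,u(1-u)\\
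&\leq1+\frac{\log k}2+\frac1e+\frac c4.
\end{aligned}\]
For $c=4k-2\log k-6$, this is less than $k-0.1$, which proves the second claim.

Now let $k=2$. Tangent lines at $b=0.29$ give
\[b\log(1/b)\leq0.29+0.238\,b,\qquad\psi(1-2b)\leq1.0644-1.3645\,b.\]
Hence, for $0<b<1/2$,
\begin{equation}\label{eq:g}
g(b)\leq0.3087-0.142\,b-0.324\,b^2.
\end{equation}
Therefore $b+g(b)+3.85\,ab\leq0.3087+4.708\,b-8.024\,b^2<0.9994$.
\end{proof}

\begin{lem}\label{lem:four}
Let $k=2$, $d\leq4n$, $1/4\leq b<1/2$ and $a=1-2b$, and assume general position. Then the supremum of $\sum\delta_i$ over admissible sequences is less than $n$.
\end{lem}
\begin{proof}
The function $b+g(b)+4ab$ equals $1$ at $b=1/3$. It is strictly decreasing for $b\geq1/3$, since $b+4ab$ is, and since
\[g'(b)=(\log(1/b)-1)\psi(a)-2b\log(1/b)\psi'(a)\leq0.1-b\log(1/b)<0\]
in that range. Thus (\ref{eq:A2}) suffices for $b>1/3$.

Let $1/4\leq b\leq1/3$. Then $\kappa=\lambda b=1/a$. With $t_i$ and $U$ as in the proof of Lemma \ref{lem:basic}, we have $1\leq U\leq3$. The function
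\[\phi(t)=ab+(b-ab)t-ba^{1-t}\]
is concave and vanishes at $0$ and $1$. Let $\sigma=\phi(1/3)$. Then
\[\phi(t)\geq\sigma\min\bigl(3t,\tfrac32(1-t)\bigr)\ \text{ on }[0,1],\qquad 3\sigma\leq b-ab\leq2ab.\]
Keeping the terms that were discarded in Lemma \ref{lem:basic}, we have
\[\sum_i\delta_i\leq n(b+g(b))+d\,ab-\Gamma,\quad\Gamma=(b-ab)\Bigl(nU-\sum_it_i\Bigr)+\sum_i\phi(t_i).\]

Let $r$ be the number of $i$ with $t_i>1/3$; it is either $0$ or a descent. If $r<d$, Lemma \ref{lem:deggen} gives $\sum_{i\leq r}t_i\leq nU-n/2$, and so
\[\Gamma\geq3\sigma\Bigl(nU-\sum_{i\leq r}t_i\Bigr)\geq\tfrac32\sigma n.\]
If $r\geq d$, then
\[\Gamma\geq\tfrac32\sigma\sum_{i\leq r}(1-t_i)\geq\tfrac32\sigma(d-3n).\]
Since $d\leq4n$ and $\frac32\sigma\leq ab$, both cases give
\[\frac1n\sum_i\delta_i\leq b+g(b)+4ab-\tfrac32\sigma=g(b)+\tfrac12b+3ab+\tfrac32ba^{2/3}.\]
The tangent line at $a=0.44$ gives $a^{2/3}\leq1.07-1.753\,b$. By (\ref{eq:g}), the right side is then at most
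\[0.3087+4.963\,b-8.953\,b^2<0.997.\qedhere\]
\end{proof}

\end{document}
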